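# Finiteness of secant-defective Grassmannians and the generic rank of large tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baur, Draisma and de Graaf conjectured that Gr(3,7), Gr(3,9) and Gr(4,8) are the only secant-defective Grassmannians Gr(k,n) with 3 ≤ k ≤ n/2. We prove the conjecture for all k ≥ 14, and for every k ≥ 3 when n is large. Thus it holds for all but finitely many Grassmannians. We also prove that tensors of format n₁×⋯×n_k have the expected generic rank whenever ∏nᵢ ≥ C(∑nᵢ)³, for an absolute constant C. The proofs degenerate tangent spaces using convex weights like those that occur in weighted PBW degenerations.

## 1. Introduction

Let $X\subset V$ be an irreducible closed cone spanning a complex vector space $V$. Put $D=\dim X$ and $N=\dim V$, and write $T_x$ for the tangent space at $x$. By Terracini's lemma, the $s$-th secant variety of $X$ has dimension $\dim(T_{x^{(1)}}+\dots+T_{x^{(s)}})$ for general points $x^{(i)}\in X$.

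We call $X$ *non-defective* if this dimension equals $\min(sD,N)$ for **every** $s$. The generic rank, meaning the least number of points of $X$ summing to a general vector, is then $\lceil N/D\rceil$.

For the cone over $\mathrm{Gr}(k,n)$ in $\Lambda^k\mathbb C^n$ we have $N=\binom nk$ and $D=k(n-k)+1$. By duality we assume $k\le n/2$. The case $k=2$ is classical. The following is the skew-symmetric counterpart of the Alexander–Hirschowitz theorem [AH].

**Conjecture** [BDG, Conjecture 4.1]. For $3\le k\le n/2$, the $s$-th secant variety of $\mathrm{Gr}(k,n)$ has the expected dimension unless $(k,n;s)$ is $(3,7;3)$, $(3,9;4)$, $(4,8;3)$ or $(4,8;4)$.

### Previous results

- The conjecture was checked by computer for $n$ up to about 15 [McG, BDG], and proved for $s\le12$ by Boralevi [Bo].
- For $k=3$, Abo, Ottaviani and Peterson [AOP2] proved it outside a window of about $n/3$ values of $s$ around $N/D$.
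- The best general result is due to Taveira Blomenhofer and Casarotti [BC]. It covers $s\le N/D-D$ and $s\ge N/D+D$.

The last two results omit the values of $s$ that determine the generic rank. To my knowledge, the full conjecture was known for only finitely many Grassmannians.

For Segre varieties, a conjectural classification is given in [AOP1], and the bound of [BC] again applies. Complete answers are known for special formats, including certain three-factor formats [St], the format $n\times n\times n$ [Li], and $2\times\dots\times2$ [CGG]. For $(\mathbb C^n)^{\otimes k}$ in general, [AOP1] leaves a window of at most $n$ values of $s$.

### New results

**Theorem A.** *There is an integer $n_0(3)$ such that, for every $k\ge3$, the Grassmannian $\mathrm{Gr}(k,n)$ is non-defective whenever $n\ge n_0(k)$. For $k\ge4$ one can take:*

| $k$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | $\ge14$ |
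|---|---|---|---|---|---|---|---|---|---|---|---|
| $n_0(k)$ | 12500 | 270 | 104 | 60 | 48 | 43 | 35 | 31 | 29 | 28 | $2k$ |

*In particular, the conjecture holds for all $k\ge14$. For all but finitely many pairs with $3\le k\le n-3$, the Grassmannian is non-defective and the generic rank in $\Lambda^k\mathbb C^n$ is*
$$\left\lceil \binom nk\Big/\big(k(n-k)+1\big)\right\rceil .$$

**Theorem B.** *There is an absolute constant $C$ such that the Segre variety in $\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_k}$, with all $n_i\ge2$, is non-defective whenever*
$$n_1\cdots n_k\ge C\,(n_1+\dots+n_k)^3 .$$
*If three of the $n_i$ are equal, one can take $C=14$.*

Thus the generic rank in $(\mathbb C^n)^{\otimes k}$ is $\lceil n^k/(kn-k+1)\rceil$ whenever $n^{k-3}\ge14k^3$. This covers all but finitely many pairs with $n\ge2$ and $k\ge4$.

Theorem A does not prove the whole conjecture. The finitely many cases below the thresholds are not treated, and I have not computed $n_0(3)$.

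### Method and credit

Our weight resembles those of Fang, Feigin, Fourier and Makhlin [FFFM], who attach degrees $s_I$ to Plücker coordinates, starting from weights $a_{p,q}$ that satisfy convexity inequalities, and then pass to initial forms. For $j\le k\le c$, take $a_{p,q}=1$ when $p>j$ and $q>c$, and $a_{p,q}=0$ otherwise. This weight system lies in their cone, and their formula gives
$$s_I=\max(0,|I\cap B|-j),\qquad B=\{1,\dots,j\}\cup\{c+1,\dots,n\}.$$

Up to scaling and an affine term, our weight is a sum of two such hinge functions, with breaks at $j$ and $j+1$. We take the limit opposite to theirs and apply it to tangent spaces. The secant problem then breaks into two halves. A tangent space may go entirely to either half, or split as $(D-1)+1$. The one-dimensional pieces turn approximate results on the halves into an exact result.

Giving each point its own linear weight follows Draisma [Dr]. The splitting $(D-1)+1$ is modelled on the differential Horace method [AH]. That method was combined with [BC] in [ABGO] for Segre–Veronese varieties of degrees at least three. It requires a divisor that can be subtracted twice from the hyperplane class, which Plücker and Segre embeddings lack. The case $k=3$ needs a further argument, given in Section 5.

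## 2. Sums of general subspaces

A *family* in a vector space $W$ is an irreducible closed subvariety of a Grassmannian of subspaces of $W$. We describe a family by its general members. By semicontinuity, the dimension of a sum of members is largest for general members.

Let a group $Q$ act linearly on $W$. Let $\mathcal P_1,\mathcal P_2$ be $Q$-stable families of subspaces of dimensions $\ell_1,\ell_2$. Write $S(m_1,m_2)$ for the sum of $m_1$ general members of $\mathcal P_1$ and $m_2$ general members of $\mathcal P_2$.

The first lemma is a two-family version of the stationarity argument of Ådlandsvik [Åd], Nenashev [Ne] and [BC].

**Lemma 1.** *Suppose a further general member of $\mathcal P_1$ meets $S(m_1,m_2)$ nontrivially. Then, for some $0\le u<\ell_1$, the space $S(m_1+u,m_2+u)$ contains a fixed nonzero submodule, and its dimension is at most*
$$\dim S(m_1,m_2)+\tbinom{\ell_1}2+(\ell_1-1)\ell_2 .$$

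*Proof.* For general $P\in\mathcal P_1$, put $\alpha(i)=\dim(P\cap S(m_1+i,m_2+i))$. This sequence is nondecreasing with values in $[1,\ell_1]$. Let $u$ be least with $\alpha(u)=\alpha(u+1)$. Then $\alpha(i)\ge i+1$ for $i\le u$, so $u<\ell_1$. For $i<u$, passing from $i$ to $i+1$ raises the dimension of the sum by at most $\ell_1-i-1+\ell_2$. This gives the bound.

Take two independent general tuples defining $S(m_1+u,m_2+u)$. Pass from one to the other by exchanging one member at a time. An exchange does not alter the intersection with $P$. Indeed, both intersections lie in the one obtained by keeping both the old and the new member, and that also has dimension $\alpha(u)$.

Hence some fixed nonzero vector lies in $S(m_1+u,m_2+u)$ for a dense open set of tuples. The vectors with this property form a $Q$-submodule. ∎

Suppose now that $\ell_1,\ell_2\le D$ and that the members of $\mathcal P_1$ span $W$. For a nonzero quotient module $\overline W$ of $W$, put
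$$\mu(\overline W)=\dim\overline W/\dim\overline P,$$
where $\overline P$ is the image of a general member of $\mathcal P_1$. A quotient is *proper* if its kernel is nonzero.

**Lemma 2.**

(a) *If $t\ge\mu(\overline W)+D$ for every nonzero quotient $\overline W$, including $W$ itself, then $S(t,0)=W$.*

(b) *Suppose $S(m_1,m_2)$ surjects onto each proper quotient of $W$, and*
$$m_1\ell_1+m_2\ell_2\le\dim W-\tfrac32D(D-1).$$
*Then the sum $S(m_1,m_2)$ is direct.*

*Proof.* (a) Any $\lfloor\mu(W)\rfloor+1$ members of $\mathcal P_1$ are dependent. By Lemma 1 with $\mathcal P_2=\{0\}$, the space $S(t,0)$ contains a fixed nonzero submodule $W_0$. It surjects onto $W/W_0$ by induction on dimension.

(b) If the sum is not direct, some member meets the sum of the others. Apply Lemma 1, interchanging the families if necessary. The enlarged sum contains a nonzero submodule and surjects onto the quotient by it, so it equals $W$. But its dimension is at most $m_1\ell_1+m_2\ell_2-1+\frac32D(D-1)<\dim W$. ∎

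## 3. The weighted degeneration

Let $V=V_0\oplus\dots\oplus V_r$ with $N_i=\dim V_i>0$. Write $\pi_i$ for the projections and $x_i=\pi_i(x)$. Assume that $X$ is stable under the one-parameter group $\lambda(z)$ acting on $V_i$ by $z^i$. Fix $1\le j\le r-2$ and assume:

> **(H)** For general $x\in X$, the spaces $M_x^-=\pi_jT_x$ and $M_x^+=\pi_{j+1}T_x$ have dimension $D-1$.

Put $W^-=V_{\le j}$ and $W^+=V_{>j}$. Let $T_x^\pm$ be the projection of $T_x$ to $W^\pm$.

Both $x$ and $\sum ix_i$ lie in $T_x$. So, by (H), the kernel of $\pi_j$ on $T_x$ is spanned by $\sum(i-j)x_i$. Every $x_i$ is nonzero for general $x$, because $X$ spans $V$. In particular $\dim T_x^-=D$. Likewise $\dim T_x^+=D$.

**Lemma 3.** *The dimension of a sum of general tangent spaces does not increase if each $T_x$ is replaced by any one of*
$$T_x^-,\qquad M_x^-\oplus\mathbb Cx_{j+1},\qquad \mathbb Cx_j\oplus M_x^+,\qquad T_x^+ .$$
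*The choice may differ from point to point.*

*Proof.* Let $g(z)$ act on $V_i$ by $z^{\phi(i)}$, where $\phi(i)=2|2i-2j-1|$. For an integer $\theta$, consider
$$g(z)\,T_{\lambda(z)^\theta x}=g(z)\lambda(z)^\theta\,T_x .$$
As $z\to0$, this tends to the span of the lowest-weight parts of the vectors in $T_x$, for the weight $\phi(i)+\theta i$ on $V_i$.

For $\theta=4$ the weight is minimal exactly on $W^-$, so the limit is $T_x^-$. For $\theta=1$ it is smallest on $V_j$ and next smallest on $V_{j+1}$. The description of the kernel of $\pi_j$ then gives the limit $M_x^-\oplus\mathbb Cx_{j+1}$. The values $\theta=-1,-4$ give the other two spaces in the same way.

The same invertible map $g(z)$ is applied at every point, so semicontinuity proves the claim. ∎

**Proposition 4.** *Let $E\ge0$ be an integer such that $\tau^\pm=\dim W^\pm/D-(E+D+1)$ is nonnegative for both signs. Suppose that the following hold for both signs and all integers $t\ge\tau^\pm$ and $p\ge0$.*

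**(S)** *The sum of $t$ general spaces $T_x^\pm$ surjects onto $W^-/V_j$, respectively $W^+/V_{j+1}$.*

**(I)** *If $tD+p(D-1)\le\dim W^\pm-E$, then $t$ general spaces $T_x^\pm$ and $p$ general spaces $M_x^\pm$ are independent.*

*Then $X$ is non-defective.*

*Proof.* It suffices to treat $s=\lfloor N/D\rfloor$ and $s=\lceil N/D\rceil$, so $\delta=sD-N$ satisfies $|\delta|<D$. Put $p=E+D$. Choose an integer $q\in[E,E+D)$ such that the equation
$$t_-D+p(D-1)+q=\dim W^-$$
has an integer solution $t_-$. Put $t_+=s-t_--p-q$. Then
$$t_+D+q(D-1)+p=\dim W^++\delta .$$
Since $q\le p$, both equations give $t_\pm\ge\tau^\pm$.

Apply Lemma 3 with the four choices used $t_-,p,q,t_+$ times, respectively. The resulting space is $S^-\oplus S^+$ with $S^\pm\subset W^\pm$.

The space $S^-$ is the sum of $t_-$ spaces $T^-_x$, of $p$ spaces $M^-_x$, and of $q$ lines $\mathbb Cx_j$, all at independent general points. Since $q\ge E$, the summands of the first two kinds are independent by (I). By (S), a proper subspace of $W^-$ containing them cannot contain $V_j$. As $\pi_jX$ spans $V_j$, each general line raises the dimension by one until $W^-$ is filled. Thus $S^-=W^-$.

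Since $p-\delta\ge E$, the same argument gives $\dim S^+=\dim W^++\min(\delta,0)$.

Each conclusion holds on a dense open subset of $X^s$, so they hold simultaneously. Their sum is $N+\min(\delta,0)=\min(sD,N)$. ∎

Let $Q^-$ be a group of linear automorphisms of $V$ preserving $X$ and every $V_{\ge i}$. Let $Q^+$ be one preserving $X$ and every $V_{\le i}$. They act on $W^-=V/V_{>j}$ and $W^+=V/V_{\le j}$, respectively. For a quotient module $\overline W\neq0$ of $W^\pm$, define $\mu(\overline W)$ using the family $T_x^\pm$, and put
$$\Delta(\overline W)=\dim W^\pm-D\,\mu(\overline W).$$

**Theorem 5.** *Assume* (H). *Suppose $\Delta(\overline W)\ge\frac32D^3+D^2$ for every proper nonzero quotient of $W^-$ and of $W^+$. Then $X$ is non-defective.*

*Proof.* The family $T_x^-$ is $Q^-$-stable. For $g\in Q^-$, the graded automorphism $\bar g=\lim_{z\to0}\lambda(z)g\lambda(z)^{-1}$ preserves $X$, and $gM_x^-=M^-_{\bar gx}$ in $W^-$. So the family $M_x^-$ is also stable. The other sign is symmetric.

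Take $E=\frac32D(D-1)$. Then $E+D+1\le\frac32D^2$, so $\tau^\pm\ge\mu(\overline W)+D$ for every proper nonzero quotient. By Lemma 2(a), $t\ge\tau^\pm$ general spaces $T_x^\pm$ span each such quotient. This gives (S), and Lemma 2(b) gives (I). ∎

## 4. Grassmannians with k ≥ 4

We use two gradings.

- **Grassmannians.** Write $\mathbb C^n=A\oplus B$ with dimensions $a\ge k$ and $b\ge3$. Put $r=\min(k,b)$ and $V_i=\Lambda^{k-i}A\otimes\Lambda^iB$.
- **Segre varieties.** Split three of the factors as $A_h\oplus B_h$, with all summands nonzero. Put $r=3$ and grade by the number of factors $B_h$.

**Lemma 6.** *In both cases $\dim\pi_iT_x=D-1$ for general $x$ and $0<i<r$. Hence* (H) *holds.*

*Proof.* The kernel is nonzero for general $x$, so it suffices to find one point where it is a line.

For the Grassmannian, choose bases $e_h$ of $A$ and $e'_h$ of $B$. Put $y_h=e_h+e_h'$ for $h\le r$, and take
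$$x=y_1\wedge\dots\wedge y_r\wedge e_{r+1}\wedge\dots\wedge e_k .$$
A basis of $T_x$ consists of $x$ and the vectors obtained by replacing one factor with some $e_h$ (where $h\le r$ or $h>k$) or some $e_h'$ (where $h>r$). Expanding the $y_h$ shows that every basis vector has a nonzero component in $V_i$.

Consider the torus that independently scales each plane $\langle e_h,e_h'\rangle$ for $h\le r$, and each remaining basis vector. It commutes with $\pi_i$. Our basis vectors have pairwise distinct weights, except that $x$ and the $r$ vectors obtained by replacing $y_h$ with $e_h$ share one weight. So the kernel lies in the span of these $r+1$ vectors.

Expand $x=\sum_{J\subset\{1,\dots,r\}}w_J$, where $J$ records the factors $e_h'$. That span consists of the vectors $\sum\psi(J)w_J$ with $\psi$ an affine function on $\{0,1\}^r$. If $\psi$ vanishes whenever $|J|=i$, exchanging two elements shows that all its linear coefficients agree. Hence $\psi$ is a multiple of $|J|-i$.

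For a Segre variety, take $x=y_1\otimes y_2\otimes y_3\otimes w$. Here $y_h$ is the sum of a basis vector of $A_h$ and one of $B_h$, and $w$ is a product of basis vectors. The same argument applies. ∎

For the Grassmannian, let $Q^-$ and $Q^+$ be the stabilizers in $GL_n$ of $B$ and $A$. The $V_i$ are pairwise non-isomorphic irreducible $GL(A)\times GL(B)$-modules, and $\mathrm{Hom}(A,B)$ maps $V_i$ nontrivially to $V_{i+1}$ for $i<r$. Hence the proper nonzero quotients of $W^-$ are the $V_{\le i}$ with $0\le i<j$.

For $i\ge1$, the image of $T_x$ in $V_{\le i}$ has dimension $D$, so $\Delta(V_{\le i})\ge N_j$. The image in $V_0$ is a tangent space to the cone over $\mathrm{Gr}(k,a)$, of dimension $D-kb$. Since $kbN_0=(a-k+1)N_1$, we get
$$\Delta(V_0)=N_1+\dots+N_j-\frac{a-k+1}{k(a-k)+1}\,N_1. \tag{1}$$
In particular, $\Delta\ge N_j$ for all these quotients when $j\ge2$.

### The cases 4 ≤ k ≤ 8

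Take $b=\lfloor n/2\rfloor$ and $j=\lfloor(k-1)/2\rfloor$. The half $W^+$ is treated by interchanging $A$ and $B$, which replaces $j$ by $k-1-j\ge2$.

Both $N_j$ and $N_{j+1}$ are at least $\binom bj\binom b{k-j}$. Therefore every $\Delta$ is at least $c_k\binom bj\binom b{k-j}$, where $c_k=1$ for $k\ge5$. By (1), we may take $c_4=0.74$ when $a\ge23$.

Also $D+1\le2k(b-1)$, so $\frac32D^3+D^2\le12k^3(b-1)^3$. Thus Theorem 5 applies if
$$R_k(b):=c_k\binom bj\binom b{k-j}\Big/(b-1)^3\ \ge\ 12k^3 .$$
Each $R_k$ is increasing for $b\geq k$, and the following values finish these cases.

| $k$ | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|
| $b$ | 6250 | 135 | 52 | 30 | 24 |
| $\lfloor R_k(b)\rfloor$ | 770 | 1507 | 2706 | 4562 | 7070 |
| $12k^3$ | 768 | 1500 | 2592 | 4116 | 6144 |

### The cases k ≥ 9

Take $b=3$ and $j=1$, and write $m=n-k\ge k$. Then $N_1\ge N_2=3\binom{n-3}{k-2}$.

The only proper nonzero quotient of $W^+$ is $V_3$. The image of $T_x$ there is a tangent space to the cone over $\mathrm{Gr}(k-3,n-3)$, of dimension $D-3m$. Using (1) and $3mN_3=(k-2)N_2$, we obtain
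$$\Delta(V_0)=N_1\Big(1-\frac{m-2}{k(m-3)+1}\Big),\qquad \Delta(V_3)=N_2\Big(1-\frac{k-2}{m(k-3)+1}\Big).$$
Both subtracted fractions are at most $1/(k-2)$. It therefore suffices that
$$3\,\frac{k-3}{k-2}\binom{n-3}{k-2}\ \ge\ \tfrac32D^3+D^2. \tag{2}$$
The following values are in millions, with the left side rounded down and the right side rounded up.

| $(k,n)$ | (9,43) | (10,35) | (11,31) | (12,29) | (13,28) | (14,28) |
|---|---|---|---|---|---|---|
| left | 47.9 | 27.6 | 18.4 | 14.3 | 12.1 | 14.3 |
| right | 43.5 | 23.8 | 16.3 | 13.0 | 11.4 | 11.6 |

Increasing $n$ by one multiplies the left side of (2) by $1+(k-2)/m$. It multiplies the right side by at most $(1+1/m)^3\le1+7/m$, so (2) persists.

Passing from $(k,2k)$ to $(k+1,2k+2)$ multiplies the left side by at least $4-2/k>3$. It multiplies the right side by at most $(1+1/k)^6<2$, so (2) again persists.

This proves Theorem A for $k\ge4$. ∎

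## 5. Grassmannians with k = 3

Here $N/D\sim n^2/18$, while the error $\frac32D(D-1)$ in Lemma 2 is about $13.5n^2$. There are too few points to absorb it. We will verify the hypotheses of Proposition 4 with $E=O(n^{3/2})$.

Let $u=(u_1,u_2,u_3)\in A^3$ and $\beta=(\beta_1,\beta_2,\beta_3)\in B^3$ be linearly independent triples. Define two subspaces of $\Lambda^2A\otimes B$:
$$K(u)=\Lambda^2\langle u_1,u_2,u_3\rangle\otimes B,$$
$$M(u,\beta)=K(u)+\sum_{h<l}\{(v\wedge u_h)\otimes\beta_l-(v\wedge u_l)\otimes\beta_h: v\in A\}.$$

For $x=\bigwedge_h(u_h+\beta_h)$ we have $M(u,\beta)=\pi_1T_x$. Thus $\dim K=3b$ and, by Lemma 6, $\dim M=3a+3b-9$. Both families are stable under $GL(A)\times GL(B)$, which acts irreducibly on $\Lambda^2A\otimes B$.

**Lemma 7.** *Let $a$ be sufficiently large, $\sqrt a\le b\le3\sqrt a$, and $a^2/20\le f\le a^2/8$. If*
$$3bf+(3a+3b-9)p\le b\tbinom a2, \tag{3}$$
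*then $f$ general spaces $K$ and $p$ general spaces $M$ are independent.*

*Proof.* We may take $p$ maximal subject to (3). Then the two sides of (3) differ by less than $4a$, and $4b\le p\le ab$.

**Step 1. The spaces $M$ alone are independent.** Their total dimension is at most $b\binom a2-3ba^2/20$. For large $a$ this is at most $(b-1)\binom a2-24a^2$. Lemma 2(b), with $D=4a$, proves their independence. It also proves independence when $B$ is replaced by a space of dimension $b-1$.

**Step 2. A general configuration surjects onto $\Lambda^2A\otimes(B/\mathbb C\gamma)$ for every $0\ne\gamma\in B$.**

First fix $\gamma$. General spaces $K$ and $M$ map onto general spaces of the same kinds for $B/\mathbb C\gamma$. There, $f-4b$ spaces $K$ and $p-4b$ spaces $M$ have total dimension
$$b\tbinom a2-3f-O(ab)\ \ge\ (b-1)\tbinom a2+a^2/8-O(a^{3/2}).$$
They are therefore dependent. By Step 1, some $K$ meets the sum of the other spaces. Since $\dim K<3b$ in this quotient, Lemma 1 shows that $f-b$ general spaces $K$ and $p-b$ general spaces $M$ span it.

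The parameter space of configurations is a product of $f+p$ irreducible varieties $Y_i$. An irreducible subvariety $Z$ of codimension at most $b$ dominates the product of all but at most $b$ factors. To see this, let $Z_i$ be the closure of its projection to the first $i$ factors, and discard the indices with $Z_i\ne Z_{i-1}\times Y_i$. Each discarded index contributes at least one to the codimension.

Hence the configurations failing to span the quotient by our fixed $\gamma$ have codimension greater than $b$. Since $\dim\mathbb P(B)=b-1$, Step 2 follows.

Suppose now that a general configuration is dependent. By (3), it is annihilated by a nonzero functional $H$. For $\gamma\in B$, let $H_\gamma$ be the skew form $H(\,\cdot\otimes\gamma)$ on $A$.

**Step 3. Every $H_\gamma$ with $\gamma\ne0$ has rank at least $14b$.**

By Step 2, $H_\gamma\ne0$. Skew forms of rank less than $14b$ form a variety of dimension at most $14ab$. For a fixed nonzero form, vanishing on $\Lambda^2\langle u_1,u_2,u_3\rangle$ imposes at least one condition on $u$. As $f>14ab$, no nonzero form of such low rank vanishes in this way for all $f$ general triples.

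**Step 4. Differentiating a relation.** This device goes back to Terracini; see [CC].

By Step 1, some $K$ meets the sum of the other spaces. By symmetry and generality, every $K$ does. Fix one of them, $K(u)$, and a relation whose component in it is
$$(u_2\wedge u_3)\otimes\gamma_1+(u_3\wedge u_1)\otimes\gamma_2+(u_1\wedge u_2)\otimes\gamma_3\ne0 .$$

The summation map has locally constant rank at a general configuration. So the relation extends holomorphically when $u$ moves and the other spaces stay fixed. Differentiate it and apply $H$. Derivatives of the coefficients contribute zero, because $H$ annihilates the configuration. Varying $u_1,u_2,u_3$ in turn gives
$$H_{\gamma_2}(u_3,\cdot)=H_{\gamma_3}(u_2,\cdot),\qquad
H_{\gamma_3}(u_1,\cdot)=H_{\gamma_1}(u_3,\cdot),\qquad
H_{\gamma_1}(u_2,\cdot)=H_{\gamma_2}(u_1,\cdot). \tag{4}$$

Fix any $H$ with the rank property of Step 3. For fixed $(\gamma_1,\gamma_2,\gamma_3)\neq0$, equations (4) impose at least $14b$ independent linear conditions on $u$. Letting this triple vary in $\mathbb P^{3b-1}$, the possible $u$ form a set of codimension at least $11b$.

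This restriction applies to each of the $f$ triples. Letting $H$ vary, the possible $f$-tuples therefore have codimension at least $11bf-b\binom a2>0$. This contradicts generality. ∎

From now on $n=a+b$ with $|a-b|\le1$. Thus $D=3n-8$, $j=1$, and $W^-=\Lambda^3A\oplus(\Lambda^2A\otimes B)$.

**Lemma 8.** *Let $a$ be sufficiently large. Suppose $f\ge a^2/20$, $f+p\le a^2/8$, and*
$$3bf+(D-1)p\le N_1-6a^{3/2}.$$
*Then $f$ general spaces $K$ and $p$ general spaces $M$ are independent.*

*Proof.* Write $B=\bigoplus_lB_l$ with $\sqrt a\le b_l=\dim B_l\le3\sqrt a$. There are at most $2\sqrt a$ blocks. Put $F=f+p$ and
$$c_l=\left\lfloor\frac{b_l\left(\binom a2-3F\right)}{3a-9}\right\rfloor\ge0 .$$
The hypothesis reads $3bF+(3a-9)p\le b\binom a2-6a^{3/2}$. Hence $\sum c_l\ge p$, and we can write $p=\sum p_l$ with $0\le p_l\le c_l$.

For each $l$, specialize $p_l$ of the triples $\beta$ to general triples in $B_l$. Such a space $M(u,\beta)$ is the direct sum of a space $M$ in block $l$ and a space $K(u)$ in every other block.

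Block $l$ now contains $p_l$ general spaces $M$ and $F-p_l$ general spaces $K$, where $f\le F-p_l\le F$. Their total dimension is $3b_lF+(3a-9)p_l\le b_l\binom a2$. Lemma 7 applies in every block. ∎

Let $\varepsilon(n)$ be the least integer $e\ge0$ such that $s$ general tangent spaces to the cone over $\mathrm{Gr}(3,n)$ are independent whenever $s(3n-8)\le\binom n3-e$. Lemma 2(b) gives $\varepsilon(n)\le14n^2$.

**Lemma 9.** *Let $a$ be sufficiently large. Suppose $t\ge a^2/17$, $p\ge0$, and*
$$tD+p(D-1)\le\dim W^--\varepsilon(a)-7a^{3/2}.$$
*Then $t$ general spaces $T_x^-$ and $p$ general spaces $M_x^-$ are independent.*

*Proof.* We have $\dim W^-\sim2a^3/3$ and $D\sim6a$. Hence $\dim W^-/D\sim a^2/9$, and $t+p\le a^2/8$.

The limits of $T^-_{\lambda(z)x}$ as $z\to0$ and $z\to\infty$ are, respectively,
$$\pi_0T_x\oplus K(u)\qquad\text{and}\qquad\mathbb Cx_0\oplus M(u,\beta).$$
For the first, $\pi_0T_x$ has dimension $D_0=3a-8$, so $T_x^-\cap V_1$ has dimension $3b$, and it contains $K(u)$. The second follows from the description of the kernel of $\pi_1$ in Section 3.

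Put
$$f=\left\lfloor\frac{N_0-\varepsilon(a)-t}{D_0-1}\right\rfloor .$$
Then $f\sim a^2/18$, so $a^2/20\le f\le t$. Specialize $f$ of the spaces $T_x^-$ to the first limit and the other $t-f$ to the second.

In $V_0$ we obtain $f$ general tangent spaces and $t-f$ general points of the cone over $\mathrm{Gr}(3,a)$. Their total dimension $fD_0+t-f$ lies between $N_0-\varepsilon(a)-D_0$ and $N_0-\varepsilon(a)$. The tangent spaces are independent by the definition of $\varepsilon(a)$. The general points preserve independence because the cone spans $V_0$.

In $V_1$ we obtain $f$ spaces $K$ and $t-f+p$ spaces $M$. Their total dimension is at most $N_1-7a^{3/2}+D_0\le N_1-6a^{3/2}$. They are independent by Lemma 8. ∎

**Proof of Theorem A for $k=3$.** Lemma 9 also holds for $W^+$, with $a$ and $b$ interchanged. Apply it on both sides with $p=0$ and $t=t_\pm$ maximal. These values satisfy $t_\pm\sim a^2/9$, so the lemma applies.

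By Lemma 3, $t_-+t_+$ general tangent spaces to $X$ are independent. Consequently, for large $n$,
$$\varepsilon(n)\le\varepsilon(a)+\varepsilon(b)+7a^{3/2}+7b^{3/2}+2D\le\varepsilon(a)+\varepsilon(b)+6n^{3/2}.$$
Since $a^{3/2}+b^{3/2}\le\frac34n^{3/2}$ for large $n$, induction gives $\varepsilon(n)\le c\,n^{3/2}$ for some constant $c\ge24$.

Now take $E=\lceil(c+7)n^{3/2}\rceil$ in Proposition 4. Then $\tau^\pm\sim a^2/9$, so (I) follows from Lemma 9. By Lemma 2(a), the irreducible module $\Lambda^3A$ is spanned by $t$ general spaces $\pi_0T_x$ once $t\ge N_0/D_0+D_0\sim a^2/18$. The same holds for $\Lambda^3B$. This gives (S), and Proposition 4 completes the proof. ∎

## 6. Segre varieties

Put $\Sigma=\sum n_i$, so that $\frac32D^3+D^2\le\frac32\Sigma^3$. The hypothesis of Theorem B, with $C\ge14$, forces $k\ge4$.

Split three factors as $A_i\oplus B_i$, with dimensions $a_i,b_i\ge1$, and take $j=1$. Let $Q^-$ and $Q^+$ be the subgroups of $\prod GL_{n_i}$ stabilizing all the $B_i$ and all the $A_i$, respectively. Put
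$$\kappa=1+\sum_{i=1}^3b_i/a_i,\qquad\kappa'=1+\sum_{i=1}^3a_i/b_i .$$

We have $W^-=V_0\oplus U_1\oplus U_2\oplus U_3$, where $U_i$ is the summand involving $B_i$. Thus $\dim U_i=N_0b_i/a_i$ and $\dim W^-=\kappa N_0$.

The four summands are pairwise non-isomorphic irreducible modules for $Q^-\cap Q^+$, and $V_0$ generates $W^-$ under $Q^-$. So the proper nonzero quotients are
$$\overline W_J=W^-\Big/\bigoplus_{i\in J}U_i,\qquad \emptyset\ne J\subset\{1,2,3\}.$$

The kernel of $T_x\to V_0$ is the direct sum of three spaces, obtained by replacing the $i$-th split factor of $x$ with $B_i$. The $i$-th space projects injectively into $U_i\subset W^-$. Hence the image of $T_x$ in $\overline W_J$ has dimension $D-b_J$, where $b_J=\sum_{i\in J}b_i$. It follows that
$$\Delta(\overline W_J)=\sum_{i\in J}\frac{D-a_i\kappa}{D-b_J}\,\dim U_i. \tag{5}$$
The formula for $W^+$ is obtained by interchanging the $a_i$ and $b_i$.

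**Proof of Theorem B.** Suppose we can choose the splitting so that, for an absolute constant $\eta>0$ and all $i$,
$$a_i\kappa\le0.99D,\qquad b_i\kappa'\le0.99D,\qquad \min(a_i,b_i)\ge\eta(a_i+b_i). \tag{6}$$
Then (5) gives $\Delta\ge0.01\eta^3N$ on both sides, and Theorem 5 applies once $C\ge150\eta^{-3}$.

To find such a splitting, order the factors so that $n_1\ge\dots\ge n_k$. Let $L$ be a large absolute constant.

*Case 1: $n_4\ge L$.* Split the second, third and fourth factors, with
$$(b_1,b_2,b_3)=(\lfloor0.3n_2\rfloor,\lfloor0.4n_3\rfloor,\lfloor0.4n_4\rfloor).$$
As $L\to\infty$, we have $\kappa\to58/21$ and $\kappa'\to19/3$ uniformly. Fix $L$ large enough that
$$a_1\kappa,\ b_1\kappa'\le1.95\,n_2,\qquad a_i\kappa,\ b_i\kappa'\le2.6\,n_3\quad(i=2,3),$$
and that each summand has at least a quarter of the dimension of its factor. Since $D\ge n_1+n_2+n_3\ge\max(2n_2,3n_3)$, condition (6) holds with $\eta=1/4$.

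*Case 2: $n_4<L$.* Taking $C>L^3$ forces $k\ge7$, since otherwise $N\le L^3\Sigma^3$. Split the last three factors with $b_i=1$, and put $\alpha=n_{k-2}-1$. Then $a_i\kappa\le4\alpha$ and $b_i\kappa'\le4\alpha$, whereas $D\ge(k-2)\alpha\ge5\alpha$. So (6) holds with $\eta=1/L$.

This proves the first assertion.

Finally, suppose three factors have the same dimension $n$. Split each with $a=\lceil n/2\rceil$ and $b=\lfloor n/2\rfloor$, and enlarge $Q^\pm$ by the permutations of these factors. Only the quotient with $J=\{1,2,3\}$ remains.

Since $k\ge4$, we have $D-3b\ge3a-1\ge2a$. Hence (5) gives
$$\Delta=N_1\Big(1-\frac a{D-3b}\Big)\ge N_1/2 .$$
On the other side, likewise, $\Delta\ge N_2/2$. Now $N_1\ge N_2=3ab^2N/n^3\ge2N/9$, the worst case being $n=3$. So every $\Delta$ is at least $N/9$, and Theorem 5 applies when $N\ge14\Sigma^3$. ∎
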